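\documentclass[11pt]{article}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{observation}[thm]{Observation}

\newenvironment{claimth}{\par\smallskip\noindent\underline{Claim:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill $\blacksquare$\par\smallskip}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\tr}{^{\mathsf{T}}}
\DeclareMathOperator{\rank}{rank}
\setlist[enumerate]{itemsep=0em}

\title{Testing for a fixed vertex-minor in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \textit{vertex-minor} of a graph is obtained by local complementations and vertex deletions. For every fixed graph $H$, we give a polynomial-time algorithm which decides whether a graph has a vertex-minor isomorphic to $H$, answering a question of Oum from 2005. We also prove the conjecture that every graph of sufficiently large rank-width has an $H$-irrelevant vertex.
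\end{abstract}

\section{Introduction}

We show that any fixed graph can be detected as a vertex-minor in polynomial time. The algorithm rests on an irrelevant vertex theorem which holds in all graphs, and whose proof needs neither a grid theorem nor a structure theorem.

Graphs are finite and, except in the discussion of immersions below, simple. \textit{Locally complementing} at a vertex $v$ replaces the subgraph induced on the neighbors of $v$ by its complement. Two graphs are \textit{locally equivalent} if they are related by a sequence of local complementations. A \textit{vertex-minor} of $G$ is an induced subgraph of a graph locally equivalent to $G$.

Robertson and Seymour \cite{RS13} proved that a fixed minor can be detected in polynomial time. In 2005, Oum asked whether the same holds for a fixed vertex-minor $H$; see \cite[Section 2]{BGMMW}, and \cite{KimOum} for a survey of the area. The problem is NP-complete when $H$ is part of the input \cite{DHW}. Courcelle and Oum \cite{CourcelleOum} solved it on graphs of bounded rank-width. Combined with the grid theorem of Geelen, Kwon, McCarty, and Wollan \cite{GKMW}, their result settles the case where $H$ is a circle graph.

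Recent work approaches the general case through immersions. Vertex-minors of a circle graph with a few added vertices can be studied through full immersions in a group-labeled $4$-regular graph. With this motivation, Eleftheriadis, McCarty, McFarland, Protopapas, and Wollan \cite{EMMPW} described the $4$-edge-connected Eulerian group-labeled graphs which exclude a full immersion. Barabash, Geelen, McCarty, McFarland, and Wollan \cite{BGMMW} then showed that full immersion testing is fixed-parameter tractable in $4$-regular graphs labeled by binary vectors. They deduced an algorithm and an irrelevant vertex theorem for circle graphs with a bounded number of apex vertices, under a containment relation which ignores adjacencies between the apices. They also stated the irrelevant vertex conjecture for general graphs, and proposed to approach it through an announced structure theorem of Geelen, McCarty, and Wollan. We work directly with arbitrary graphs, and circle graphs play no part in our proofs.

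All matrices are over $\F$. We write $A[X,Y]$ for the submatrix of $A$ with rows $X$ and columns $Y$, and $A[X]$ for $A[X,X]$. We write $X-Y$ for set difference, and $X+v$ and $X-v$ for adding and removing one element.

\subsection{Isotropic systems}

It is convenient to use Bouchet's isotropic systems \cite{Bouchet87,Bouchet88}, in which local equivalence becomes a change of coordinates.

Let $K=\F^2$ with its non-degenerate alternating form, and let $K^\times=K-\{0\}$. For a finite set $V$, equip $K^V$ with the sum of the forms on its coordinates. An \textit{isotropic system} on $V$ is a subspace $L$ of $K^V$ with $L=L^\perp$; in particular $\dim L=|V|$. We write $V(L)=V$ and call its elements \textit{vertices}. An \textit{assignment} on $Z\subseteq V$ is a map $\sigma\colon Z\to K^\times$. It determines the \textit{minor}
\[
L/\sigma=\{z|_{V-Z} : z\in L \text{ and } z_v\in\{0,\sigma_v\}\text{ for all } v\in Z\},
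\]
which is an isotropic system on $V-Z$ \cite{Bouchet87}. We write $L/(v,a)$ when $Z=\{v\}$ and $\sigma_v=a$. Thus there are three ways to remove a vertex, and removals of different vertices commute.

A \textit{presentation} $(A,c,d)$ of $L$ consists of a symmetric $V\times V$ matrix $A$, with arbitrary diagonal, and a basis $(c_v,d_v)$ of $K$ for each $v\in V$, such that
\[
L=\{(\xi_v c_v+(A\xi)_v d_v)_{v\in V} : \xi\in\F^V\}.
\]
The following facts are immediate from the definitions.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Given bases $(c_v,d_v)$ belong to a presentation if and only if no non-zero $z\in L$ has $z_v\in\{0,d_v\}$ for all $v$. The matrix $A$ is then unique.
\item\label{P2} Replacing $c_v$ by $c_v+d_v$ changes the entry $A[v,v]$ and no other.
\item\label{P3} For $Q\subseteq V$, the \textit{restriction} $(A[Q],c|_Q,d|_Q)$ presents the minor $L/(d|_{V-Q})$.
\end{enumerate}
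A graph is a \textit{fundamental graph} of $L$ if its adjacency matrix occurs in a presentation of $L$. Every graph is a fundamental graph of some isotropic system, as we may choose the bases arbitrarily.

\begin{thm}[Bouchet \cite{Bouchet88}]\label{thm:bouchet}
Let $G$ be a fundamental graph of $L$. The fundamental graphs of $L$ are exactly the graphs locally equivalent to $G$, and the fundamental graphs of minors of $L$ are exactly the vertex-minors of $G$.
\end{thm}

For $C\subseteq V$, let $L_C$ be the space of vectors of $L$ which vanish outside $C$, and let $\lambda_L(C)=|C|-\dim L_C$. We omit the subscript of $\lambda$ when there is no ambiguity. In every presentation,
\[
\lambda_L(C)=\rank A[C,V-C].
\]
So $\lambda_L$ is the \textit{cut-rank} function of each fundamental graph. It is symmetric and submodular \cite{OumSeymour}.

\subsection{Irrelevant vertices}

A set $X\subseteq V$ is \textit{well-linked} in $L$, or in a fundamental graph of $L$, if
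\[
\lambda(C)\geq\min\{|X\cap C|,|X-C|\}\qquad\text{for all }C\subseteq V.
\]
Subsets of well-linked sets are well-linked. A \textit{rank-decomposition} of a graph is a subcubic tree whose leaves are the vertices of the graph. Its \textit{width} is the largest cut-rank of the set of leaves on one side of an edge, and the \textit{rank-width} of the graph is the smallest possible width.

\begin{thm}[Oum and Seymour \cite{OumSeymour}]\label{thm:OS}
If a graph has no well-linked set of size $w$, then its rank-width is at most $w$. For fixed $w$, a rank-decomposition of such a graph of width at most $3w+1$ can be found in polynomial time.
\end{thm}

The central result of the paper says that only boundedly many vertices of a well-linked set can be essential for a given minor.

\begin{restatable}{thm}{flexible}\label{thm:flexible}
For every integer $k\geq0$ there is a computable positive integer $m(k)$ with the following property. Let $R=L/\tau$ be a minor of an isotropic system $L$ on a set $T$ with $\lambda_L(T)\leq k$. Let $X\subseteq V(L)-T$ be a well-linked set of size $m(k)$, and let $\varphi$ be any assignment on $X$. Then $R$ is a minor of $L/(v,\varphi_v)$ for some $v\in X$. For fixed $k$, such a vertex $v$ can be found from $L$, $\tau$, $X$, and $\varphi$ in polynomial time.
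\end{restatable}

A vertex $v$ of a graph $G$ is \textit{$H$-irrelevant} if, for every graph $G'$ locally equivalent to $G$, the graph $G'-v$ has a vertex-minor isomorphic to $H$ exactly when $G$ does. Theorem~\ref{thm:flexible} implies the irrelevant vertex conjecture stated in \cite[Section 2]{BGMMW}.

\begin{restatable}{thm}{irrelevant}\label{thm:irrelevant}
Let $H$ be a graph with $h$ vertices. Every well-linked set of size $h+m(h)$ in a graph contains an $H$-irrelevant vertex. In particular, every graph of rank-width greater than $h+m(h)$ has an $H$-irrelevant vertex.
\end{restatable}

\subsection{The algorithm}

Theorem~\ref{thm:flexible} locates its vertex only when the minor is already known, so it does not by itself give a testing algorithm. We close this gap with a branching argument, and obtain the following rooted result. The set $T$ may be large; only its cut-rank is bounded.

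\begin{restatable}{thm}{rooted}\label{thm:rooted}
For every fixed $k$ there is a deterministic polynomial-time algorithm which, given an isotropic system $L$ and a set $T$ with $\lambda_L(T)\leq k$, lists all minors of $L$ on $T$, each with an assignment which produces it.
\end{restatable}

In terms of graphs, this answers Oum's question.

\begin{restatable}{thm}{mainthm}\label{thm:main}
Each of the following can be decided in deterministic polynomial time.
\begin{enumerate}
\item For a fixed graph $H$: whether a given graph $G$ has a vertex-minor isomorphic to $H$.
\item For a fixed integer $k$: whether $H$ is a vertex-minor of $G$, given graphs $G$ and $H$ such that $V(H)$ is a subset of $V(G)$ of cut-rank at most $k$.
\end{enumerate}
\end{restatable}

Taking $H$ to be a perfect matching in the second part decides whether a fixed number of Bell pairs on prescribed qubits can be extracted from a graph state by single-qubit Clifford operations, Pauli measurements, and classical communication. That problem is NP-complete when the number of pairs is unbounded \cite{DHWBell}.

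The algorithms are uniform, but the exponent in the running time is a very large computable function of $|V(H)|$ or $k$. We do not prove the stronger conjecture of \cite{BGMMW} that the exponent can be made independent of $H$.

\subsection{Outline}

Section~\ref{sec:rerouting} gives a linear-algebraic way to change an assignment without changing the resulting minor. Section~\ref{sec:rank} studies periodic presentations, which we call ladders. We show that a long connected ladder either allows the change we want or has positive but bounded rank. In Section~\ref{sec:doubling} we use well-linkedness to double the rank of a ladder, and deduce Theorems~\ref{thm:flexible} and~\ref{thm:irrelevant}. Section~\ref{sec:algorithm} contains the algorithm and the proofs of Theorems~\ref{thm:rooted} and~\ref{thm:main}.

\section{Rerouting a minor}\label{sec:rerouting}

Let $L$ be an isotropic system on $V$. For disjoint $Q_1,Q_2\subseteq V$, let
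\[
\kappa_L(Q_1,Q_2)=\min\{\lambda_L(C): Q_1\subseteq C\subseteq V-Q_2\}.
\]
This number, and a set attaining it, can be computed in polynomial time by submodular function minimization \cite{IFF}.

Our aim in this section is the following lemma. It is an algorithmic form of an argument of Geelen, Kwon, McCarty, and Wollan \cite[Claim 4.3.1]{GKMW}. We give the proof because its ingredients are needed again later.

\begin{restatable}{lemma}{shrink}\label{lem:shrink}
Suppose we are given a minor $L_0=L/\sigma$ on a set $Q$, a presentation of $L_0$, and disjoint sets $Q_1,Q_2\subseteq Q$ with $\kappa_L(Q_1,Q_2)\geq h$. In polynomial time we can find a minor $L'$ of $L$ with $Q\subseteq V(L')$ and a presentation $(A,c,d)$ of $L'$ such that
\begin{enumerate}
\item its restriction to $Q$ is the given presentation of $L_0$,
\item $\kappa_{L'}(Q_1,Q_2)\geq h$, and
\item the rows $A[v,Q]$, for $v\in V(L')-Q$, are pairwise distinct.
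\end{enumerate}
\end{restatable}

We begin with two standard facts.

\begin{lemma}\label{lem:extend}
Every presentation of a minor $L/\sigma$ is the restriction of a presentation of $L$, which can be found in polynomial time given $\sigma$.
\end{lemma}
\begin{proof}
By induction we may assume that the minor is $L/(v,a)$. Let $z^*\in K^V$ have value $a$ at $v$ and $0$ elsewhere. Suppose that $z\in L$ has $z_v\in\{0,a\}$ and $z_w\in\{0,d_w\}$ for all $w\neq v$. Then $z\in\{0,z^*\}$, by \ref{P1} applied to the minor.

If $z^*\notin L$, set $d_v=a$. If $z^*\in L$, then every $z\in L$ is orthogonal to $z^*$ and so has $z_v\in\{0,a\}$. In this case the three minors at $v$ are equal, and we take any $d_v\in K^\times-a$. Complete $d_v$ to a basis. In both cases \ref{P1} gives a presentation of $L$, and its restriction is the given one by \ref{P3} and uniqueness.
\end{proof}

In particular, every isotropic system has a presentation, and by \ref{P2} it has a fundamental graph. Comparing ranks of submatrices also shows that if $L'$ is a minor of $L$ on $V'$, then for all $C\subseteq V$,
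\begin{equation}\label{eq:monotone}
\lambda_{L'}(C\cap V')\leq\lambda_L(C)\leq\lambda_{L'}(C\cap V')+|V-V'|.
\end{equation}
Hence a set which is well-linked in $L'$ is well-linked in $L$.

\begin{lemma}[Oum \cite{Oum05}]\label{lem:twothree}
Let $v\in V$, let $a_1,a_2\in K^\times$ be distinct, and let $C_1,C_2\subseteq V-v$. Then
\[
\lambda_{L/(v,a_1)}(C_1)+\lambda_{L/(v,a_2)}(C_2)\geq\lambda_L(C_1\cap C_2)+\lambda_L((C_1\cup C_2)+v)-1.
\]
Consequently, if $v\notin Q_1\cup Q_2$ and $\kappa_L(Q_1,Q_2)\geq h$, then $\kappa_{L/(v,a)}(Q_1,Q_2)\geq h$ for at least two of the three values $a\in K^\times$.
\end{lemma}
\begin{proof}
Let $E_i=\{z\in L_{C_i+v}: z_v\in\{0,a_i\}\}$. This space maps onto $(L/(v,a_i))_{C_i}$, so the left side is at least $|C_1|+|C_2|-\dim E_1-\dim E_2$. The inequality follows because $E_1\cap E_2=L_{C_1\cap C_2}$ and $E_1+E_2\subseteq L_{(C_1\cup C_2)+v}$. If the last assertion failed for two values, the inequality would give $2(h-1)\geq2h-1$.
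\end{proof}

Let $(A,c,d)$ present $L$, let $T\subseteq V$, and let $W=V-T$. For a $W\times T$ matrix $Y$, put
\[
\widehat Y=A[W,T]+A[W]\,Y.
\]
We call $Y$ a \textit{rerouting over $T$} if
\begin{enumerate}
\item every row of $Y$ lies in the row space of $A[W,T]$,
\item $A[T,W]\,Y=0$, and
\item for each $v\in W$, the rows $Y_v$ and $\widehat Y_v$ span a space of dimension at most one.
\end{enumerate}
The rerouting \textit{frees} $v$ if $\widehat Y_v=0$.

\begin{lemma}\label{lem:rerouting}
Let $R$ be the minor presented by the restriction of $(A,c,d)$ to $T$. From a rerouting $Y$ over $T$ we can construct an assignment $\tau$ on $W$ with $L/\tau=R$ such that $\tau_v=c_v$ whenever $Y$ frees $v$, and $\tau_v\neq d_v$ whenever $Y_v\neq0$.
\end{lemma}
\begin{proof}
Set $\tau_v=c_v$ if $\widehat Y_v=0$, set $\tau_v=d_v$ if $Y_v=0\neq\widehat Y_v$, and set $\tau_v=c_v+d_v$ if $Y_v=\widehat Y_v\neq0$. These are the only possibilities.

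For $\eta\in\F^T$, let $z\in L$ correspond to the vector $\xi$ which is $\eta$ on $T$ and $Y\eta$ on $W$. Since $A[T,W]Y=0$, the restriction $z|_T$ is the element of $R$ corresponding to $\eta$. For $v\in W$ we have $z_v=(Y_v\eta)c_v+(\widehat Y_v\eta)d_v\in\{0,\tau_v\}$. So $R\subseteq L/\tau$, and both spaces have dimension $|T|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
Starting from $L$, we maintain a minor $L'$ with $\kappa_{L'}(Q_1,Q_2)\geq h$, together with an assignment producing $L_0$ from $L'$. Use Lemma~\ref{lem:extend} to extend the presentation of $L_0$ to a presentation $(A,c,d)$ of $L'$. We are done unless there are distinct $v,w\notin Q$ with $A[v,Q]=A[w,Q]$.

Call this common row $r$. Let $Y_v=Y_w=r$, and let all other rows of $Y$ be zero. Then $Y$ is a rerouting over $Q$, because $r\tr r+r\tr r=0$ and both $\widehat Y_v$ and $\widehat Y_w$ are multiples of $r$. Either $Y_v\neq0$ or $Y$ frees $v$. So Lemma~\ref{lem:rerouting} gives an assignment $\tau$ producing $L_0$ with $\tau_v\neq d_v$. Thus we have assignments producing $L_0$ from both $L'/(v,d_v)$ and $L'/(v,\tau_v)$. By Lemma~\ref{lem:twothree}, one of these two minors still has $\kappa(Q_1,Q_2)\geq h$. Replace $L'$ by that minor and repeat.
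\end{proof}

\section{Bounding the rank of a ladder}\label{sec:rank}

Fix an integer $k\geq0$ and a set $T$. Let $P$ be a finite set with a distinguished element $x$, and let $\ell\geq2$. A \textit{ladder} with \textit{pattern} $P$ and \textit{length} $\ell$ is a presentation $(A,c,d)$ whose vertex set is the disjoint union of $T$ and $\ell$ copies $\{p^i:p\in P\}$ of $P$, called \textit{rungs}, with the following property. There are matrices $u$, $M_0$, and $M$, with $\rank u\leq k$, such that for all $p,q\in P$, all $t\in T$, and all rung indices $i,j$,
\[
A[p^i,t]=u_{pt},\qquad A[p^i,q^i]=(M_0)_{pq},\qquad A[p^i,q^j]=M_{pq}\ \text{ if } i<j.
\]
In the setting of $4$-regular graphs, the picture to have in mind is a bundle of trails which run side by side and meet each other periodically.

Put $N=M_0+M$ and $\omega=M+M\tr$. Since $M_0$ is symmetric, we also have $\omega=N+N\tr$. The \textit{rank} of the ladder is $\rank\omega$. Its \textit{pattern graph} has vertex set $P$, with distinct $p$ and $q$ adjacent if $N_{pq}=1$ or $N_{qp}=1$. Equivalently, $p$ and $q$ are adjacent if the matrices $A[\{p^i,p^j\},\{q^i,q^j\}]$, for $i\neq j$, are not constant. The ladder is \textit{connected} if its pattern graph is connected. It is \textit{rigid} if no rerouting over $T$ frees any of $x^1,\dots,x^\ell$.

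This section proves that the rank of a long rigid ladder is bounded independently of its pattern.

\begin{thm}\label{thm:rank}
Consider a rigid connected ladder with pattern $P$ and length $\ell$, where $|P|\geq2$ and $\ell\geq2^{|P|^2+2}$. Its rank is at least $2$ and less than $2^{k+1}$.
\end{thm}

The idea is to build reroutings one rung at a time. The available steps generate a finite group, so each of them can be undone further along the ladder. This group contains many symplectic transvections, and rigidity says that one of its orbits avoids a subspace of codimension at most $k$. Orbits of transvection groups over $\F$ are well understood (see Brown and Humphries \cite{BrownHumphries}), but a short direct argument suffices here.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
A \textit{state} is a $P\times T$ matrix whose rows lie in the row space of $u$. A \textit{step} from a state $g$ is another such matrix $y$ for which, for every $p\in P$, the rows $y_p$ and $(g+Ny)_p$ span a space of dimension at most one. The step \textit{leads to} the state $g+\omega y$, and it is \textit{freeing} if $(g+Ny)_x=0$. The zero matrix is a step from every state.

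\begin{claimth}
No sequence of at most $\ell/2$ steps leading from $u$ back to $u$ contains a freeing step.
\end{claimth}
\begin{claimproof}
Perform such a sequence twice and then append zero steps, to obtain steps $y_1,\dots,y_\ell$ with $\sum_i y_i=0$. Let $W$ be the union of the rungs, and let $Y$ be the $W\times T$ matrix whose block on rung $i$ is $y_i$. Then $A[T,W]Y=u\tr\sum_iy_i=0$. The block of $\widehat Y$ on rung $i$ is
\[
u+M\tr\sum_{j<i}y_j+M_0y_i+M\sum_{j>i}y_j=\Big(u+\omega\sum_{j<i}y_j\Big)+Ny_i.
\]
The expression in parentheses is the state from which $y_i$ is taken. So $Y$ is a rerouting, and it frees $x^i$ if $y_i$ is freeing. The claim follows from rigidity.
\end{claimproof}

A \textit{switch} is a pair $(S,B)$, where $S\subseteq P$ and $B$ is an invertible $S\times S$ matrix which agrees with $N[S]$ off the diagonal. Let $J$ be the $P\times P$ matrix obtained by padding $B^{-1}$ with zeros. For a state $g$, put $y=Jg$. The rows of $y$ outside $S$ are zero, and on the rows in $S$ we have
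\[
(g+Ny)_S=(B+N[S])\,y_S.
\]
As $B+N[S]$ is diagonal, $y$ is a step. It is freeing if $x\in S$ and $B_{xx}=N_{xx}$. It leads to $\gamma g$, where $\gamma=I+\omega J$.

Since $\omega[S]=B+B\tr$, we have $J\omega J\tr=J+J\tr$. Therefore
\[
\gamma(I+\omega J\tr)=I\qquad\text{and}\qquad\gamma\omega\gamma\tr=\gamma(I+\omega J\tr)\omega=\omega.
\]
So the matrices $\gamma$ of all switches generate a group $\Gamma$ of order at most $2^{|P|^2}$. Each element of $\Gamma$ is a product of fewer than $|\Gamma|$ of these generators. Hence a zero step or a switch step from any state in $\Gamma u$ belongs to a sequence of fewer than $2|\Gamma|\leq\ell/2$ steps from $u$ to $u$. Write $e_p$ for the unit row vector at $p$. The claim gives:
\begin{enumerate}[label=(\alph*)]
\item\label{a} no switch $(S,B)$ has $x\in S$ and $B_{xx}=N_{xx}$;
\item\label{b} $e_x\gamma u\neq0$ for every $\gamma\in\Gamma$.
\end{enumerate}

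Applying \ref{a} with $S=\{x\}$ shows that $N_{xx}=0$. Let $q$ be a neighbor of $x$ in the pattern graph. Applying \ref{a} with $S=\{x,q\}$ and $B=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ shows that $N_{xq}$ and $N_{qx}$ are not both $1$. So $\omega_{xq}=1$, and $\rank\omega\geq2$.

For the upper bound, let $\Gamma$ act on row vectors from the right. It preserves the alternating form $\omega(s,t)=s\omega t\tr$. For a row vector $s$, let $\gamma_s=I+\omega s\tr s$, so that $t\gamma_s=t+\omega(t,s)s$. Call $s$ a \textit{root} if $\gamma_s\in\Gamma$. Each $e_p$ is a root, by the switch with $S=\{p\}$. The set of roots is invariant under $\Gamma$, because $\gamma^{-1}\gamma_s\gamma=\gamma_{s\gamma}$.

Form a graph on the roots by joining $s$ and $t$ when $\omega(s,t)=1$, and let $\Delta$ be the component containing $e_x$. It also contains $e_q$. If $s,t\in\Delta$ are adjacent, then $s+t=s\gamma_t$ belongs to $\Delta$, and $t=s\gamma_t\gamma_s$. In particular, $\Delta$ lies in the orbit of $e_x$. Call $su$ the \textit{label} of $s$. By \ref{b}, every element of $\Delta$ has a non-zero label. Considering $s+t$, we conclude that
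\begin{equation}\label{eq:labels}
\omega(s,t)=0\quad\text{whenever $s,t\in\Delta$ have the same label.}
\end{equation}

\begin{claimth}
The restriction of $\omega$ to the span of $\Delta$ has rank less than $2^{k+1}$.
\end{claimth}
\begin{claimproof}
Let $\Delta_1$ be the set of neighbors of $e_x$ in $\Delta$. It is non-empty and closed under adding $e_x$, so its span contains $e_x$. If $e_x,t_1,\dots,t_j$ is a shortest path in $\Delta$, then by induction each sum $t_1+\dots+t_i$ lies in $\Delta_1$. So $\Delta_1$ and $\Delta$ have the same span.

Let $s,s',t,t'\in\Delta_1$ with $su=s'u$ and $tu=t'u$. We show that $\omega(s+s',t+t')=0$, that is, that the two numbers
\[
\varepsilon=\omega(s,t)+\omega(s',t')\qquad\text{and}\qquad\varepsilon'=\omega(s,t')+\omega(s',t)
\]
are equal. By the symmetry between $t$ and $t'$, it is enough to show that $\varepsilon=0$ implies $\varepsilon'=0$. Adding $e_x$ to both $t$ and $t'$ changes all four terms above and preserves the hypotheses. So if $\varepsilon=0$, we may assume that $\omega(s,t)=\omega(s',t')=1$. Then $s+t$ and $s'+t'$ lie in $\Delta$ and have the same label. Three applications of \eqref{eq:labels} give
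\[
0=\omega(s+t,s'+t')=\omega(s,s')+\omega(t,t')+\varepsilon'=\varepsilon'.
\]

Thus $\omega$ vanishes on the subspace spanned by all sums of two elements of $\Delta_1$ with equal labels. There are fewer than $2^k$ non-zero labels, so this subspace has codimension less than $2^k$ in the span of $\Delta_1$. The rank in question is at most twice this codimension.
\end{claimproof}

\begin{claimth}
For each $p\in P$, either $e_p\in\Delta$ or $e_p\omega=0$.
\end{claimth}
\begin{claimproof}
Let $P_0=\{p:e_p\omega=0\}$ and $P_1=\{p:e_p\in\Delta\}$, and let $P_2$ be the rest of $P$. These sets are disjoint, and $\omega[P_1,P_2]=0$. Suppose that $P_2\neq\emptyset$. Take a shortest path from $P_1$ to $P_2$ in the pattern graph, with vertex set $S$ and ends $a\in P_1$ and $b\in P_2$. Its interior lies in $P_0$, so $\omega[S]=0$. Hence $N[S]$ is symmetric, and off the diagonal it is the adjacency matrix of the path.

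Order $S$ along the path. Let $E$ have ones on the diagonal and immediately below it, and zeros elsewhere. Then $B=EE\tr$ has determinant $1$, and $(S,B)$ is a switch. Deleting the first column and last row of $B$ leaves a triangular matrix with unit diagonal. So the matrix $J$ of this switch has $J_{ab}=1$.

Choose $a',b'\in P$ with $\omega_{a'a}=\omega_{b'b}=1$. Then $a'\in P_1$ and $b'\in P_2$. Within $S$, the row $e_{a'}\omega$ is non-zero only at $a$, and the row $e_{b'}\omega$ only at $b$. So
\[
s=e_{a'}(I+\omega J)=e_{a'}+e_aJ
\]
is a root with $\omega(s,e_a)=1$ and $\omega(s,e_{b'})=J_{ab}=1$. This puts $e_{b'}$ in $\Delta$, contrary to $b'\in P_2$.
\end{claimproof}

By the last claim, $\Delta$ and the radical of $\omega$ together span $\F^P$. So $\omega$ has the same rank as its restriction to the span of $\Delta$, which is less than $2^{k+1}$.
\end{proof}

\section{Doubling a ladder}\label{sec:doubling}

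Let $k$, $L$, $T$, $R$, $X$, and $\varphi$ be as in Theorem~\ref{thm:flexible}, with the size of $X$ still to be chosen. A ladder $(A,c,d)$ is \textit{anchored} if
\begin{enumerate}
\item it presents a minor of $L$,
\item its restriction to $T$ presents $R$, and
\item $x^i\in X$ and $c_{x^i}=\varphi_{x^i}$ for every $i$.
\end{enumerate}
In algorithms, an anchored ladder comes with an assignment producing its minor from $L$. By \eqref{eq:monotone}, in any presentation of a minor of $L$ whose vertex set contains $T$, the rows $A[v,T]$ with $v\notin T$ span a space of dimension at most $k$. In particular, they take at most $2^k$ values.

The main work of this section is to join the first half of an anchored ladder to its second half, so that they become one wider ladder.

\begin{lemma}\label{lem:doubling}
For all $s\geq1$ and $\ell\geq2$ there is a computable integer $h=h(k,s,\ell)\geq\ell$ with the following property. Suppose there is a connected anchored ladder of length $2h$ and rank $r$ whose pattern has size at most $s$. Then there is a connected anchored ladder of length $\ell$ and rank at least $2r$ whose pattern has size between $2$ and $2s+2$. For fixed $k$, $s$, and $\ell$, it can be found from the first ladder in polynomial time.
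\end{lemma}

Consider two sequences $(a_1,\dots,a_t)$ and $(b_1,\dots,b_t)$, each consisting of distinct vertices. They are \textit{coupled} in a matrix $A$ if $A[\{a_i,a_j\},\{b_i,b_j\}]$ is non-constant for all $i\neq j$. They remain coupled when we discard or permute indices in both at once. We need a weak form of the matrix Ramsey theorem of Ding, Oporowski, Oxley, and Vertigan \cite{DOOV}.

\begin{observation}\label{obs:coupled}
If $A[Z,Z']$ has at least $2^t$ distinct rows, then some sequence of length $t$ in $Z$ is coupled to a sequence in $Z'$.
\end{observation}
\begin{proof}
Start with $2^t$ distinct rows, and choose a column $b_1$ which is not constant on them. Keep half of the rows, all with the same entry in $b_1$, and let $a_1$ be a row with the other entry. Repeat on the rows that were kept. The chosen columns are distinct, and $A[a_i,b_i]\neq A[a_j,b_i]$ for $i<j$.
\end{proof}

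\begin{proof}[Proof of Lemma~\ref{lem:doubling}]
Let $P$, $M$, $N$, and $\omega$ belong to the given ladder. Let $Q_1$ be the union of its first $h$ rungs, let $Q_2$ be the union of its last $h$ rungs, and let $Q=T\cup Q_1\cup Q_2$. Each of $Q_1$ and $Q_2$ contains at least $h$ vertices of the well-linked set $X$, so $\kappa_L(Q_1,Q_2)\geq h$. Let $L'$ and $(A,c,d)$ be given by Lemma~\ref{lem:shrink}, and put $O=V(L')-Q$. For $v\in O$, write
\[
\alpha(v)=A[v,Q_1]\qquad\text{and}\qquad\beta(v)=A[v,Q_2].
\]
A vertex $v\in O$ is determined by $A[v,T]$, $\alpha(v)$, and $\beta(v)$.

A \textit{link} of length $t$ is a list of at most four pairwise disjoint sequences of length $t$ in which consecutive sequences are coupled, the first lies in $Q_1$, the last lies in $Q_2$, and any others lie in $O$.

\begin{claimth}
If $h$ is sufficiently large in terms of $k$ and $t$, then there is a link of length $t$.
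\end{claimth}
\begin{claimproof}
Let $E\subseteq O$ be a maximal set on which both $\alpha$ and $\beta$ are injective, and let $t_1=2^{2^t}$. Suppose first that $|E|\geq t_1$. Observation~\ref{obs:coupled} couples a sequence of $2^t$ vertices of $E$ to a sequence in $Q_1$. A second application couples $t$ of these vertices to a sequence in $Q_2$. This gives a link.

So assume that $|E|<t_1$. Define
\[
V_1=Q_1\cup\{v\in O:\beta(v)\in\beta(E)\}\qquad\text{and}\qquad V_2=V(L')-T-V_1.
\]
By maximality of $E$, every $v\in V_2\cap O$ has $\alpha(v)\in\alpha(E)$. It follows that at most $2^kt_1$ vertices of $V_1\cap O$ share a value of $\alpha$, and at most $2^kt_1$ vertices of $V_2\cap O$ share a value of $\beta$.

Since $\lambda_{L'}(V_1)\geq h$, the matrix $A[V_1,V_2]$ has rank at least $h-k$. Observation~\ref{obs:coupled} gives coupled sequences $(z_i)$ in $V_1$ and $(z_i')$ in $V_2$ of length $\lfloor\log_2(h-k)\rfloor$. Keeping at least a quarter of the indices, we may assume that each of them lies entirely in $Q$ or entirely in $O$.

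If $(z_i)$ lies in $Q_1$, it is the first sequence of the link. Otherwise, keep at least a fraction $1/(2^kt_1)$ of the indices so that the rows $\alpha(z_i)$ are distinct. Observation~\ref{obs:coupled} then couples logarithmically many of the $z_i$ to a sequence in $Q_1$, and we keep only those indices. Finally, treat $(z_i')$ in the same way, using $\beta$ and $Q_2$. The number of remaining indices tends to infinity with $h$.
\end{claimproof}

Take a link whose length $t$ is sufficiently large in terms of $k$, $s$, and $\ell$. Let $(a_i)$ and $(b_i)$ be its first and last sequences. After discarding indices, we may assume that all the $a_i$ are copies of one element of $P$, and likewise for the $b_i$. Then these vertices all lie in different rungs. Order the indices so that the rungs containing the $a_i$ increase. By the Erd\H{o}s--Szekeres theorem, we may also assume that the rungs containing the $b_i$ increase or decrease.

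Let the $i$th new rung consist of the rung containing $a_i$, the rung containing $b_i$, and the $i$th terms of the middle sequences of the link. The new rungs are disjoint copies of a set $P'$, which consists of two copies $P^{(1)}$ and $P^{(2)}$ of $P$ and at most two further elements. We distinguish the copy of $x$ in $P^{(1)}$.

There are boundedly many possibilities for the submatrix of $A$ on a new rung, between a new rung and $T$, and between two new rungs. By the pigeonhole principle and Ramsey's theorem, some $\ell$ of the new rungs, together with $T$, induce a ladder. It is anchored by \ref{P3}. Denote its matrices by $M'$, $N'$, and $\omega'$.

We have $N'[P^{(1)}]=N$, while $N'[P^{(2)}]$ is $N$ or $N\tr$ according to whether the rungs containing the $b_i$ increase or decrease. So each copy of $P$ induces a connected subgraph of the new pattern graph. Coupled sequences correspond to adjacent elements of $P'$, and so the link gives a path between the two copies through all the further elements. Thus the new ladder is connected.

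Finally, let $p\in P^{(1)}$ and $q\in P^{(2)}$. Every rung in $Q_1$ precedes every rung in $Q_2$, so in the new ladder $A[p^i,q^j]$ does not depend on $i$ and $j$. Hence $M'_{pq}=M'_{qp}$, and
\[
\omega'[P^{(1)}\cup P^{(2)}]=\begin{pmatrix}\omega&0\\0&\omega\end{pmatrix}.
\]
The new ladder therefore has rank at least $2r$.

All of the bounds used are computable. Since $|O|\leq2^{k+2hs}$, the system $L'$ has boundedly many vertices outside $T$, and the new ladder can be found in $(A,c,d)$ by exhaustive search.
\end{proof}

We can now prove Theorem~\ref{thm:flexible}, whose statement we recall.

\flexible*

\begin{proof}
Let $s_0=1$ and $s_j=2s_{j-1}+2$. Let $\ell_{k+1}=2^{s_{k+1}^2+2}$, and for $j=k,\dots,0$ let $\ell_j=2h(k,s_j,\ell_{j+1})$. Let $m(k)=2^{k+1}4^{\ell_0}$.

By Lemma~\ref{lem:extend}, we can find a presentation $(A,c,d)$ of $L$ whose restriction to $T$ presents $R$. If $d_v=\varphi_v$ for some $v\in X$, then $v$ is the required vertex by \ref{P3}. Otherwise, by \ref{P2}, we may assume that $c_v=\varphi_v$ for all $v\in X$. Some $4^{\ell_0}$ vertices $v\in X$ agree on both $A[v,T]$ and $A[v,v]$. By Ramsey's theorem, $\ell_0$ of them form, with $T$, a ladder $\Lambda_0$ with pattern $\{x\}$. This ladder is connected and anchored.

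Applying Lemma~\ref{lem:doubling} repeatedly gives connected anchored ladders $\Lambda_1,\dots,\Lambda_{k+1}$. Here $\Lambda_j$ has length $\ell_j\geq\ell_{k+1}$, a pattern of size between $2$ and $s_j$, and rank at least twice that of $\Lambda_{j-1}$. Suppose that $\Lambda_1$ and $\Lambda_{k+1}$ are both rigid. By Theorem~\ref{thm:rank}, the rank of $\Lambda_1$ is at least $2$. So the rank of $\Lambda_{k+1}$ is at least $2^{k+1}$, contradicting the same theorem.

Thus one of these ladders has a rerouting which frees some vertex $v=x^i$. We can find it by exhaustive search, as a rerouting has boundedly many rows and at most $2^k$ choices for each. The ladder is anchored, so Lemma~\ref{lem:rerouting} shows that $R$ is a minor of $L/(v,\varphi_v)$.
\end{proof}

The irrelevant vertex conjecture follows quickly.

\irrelevant*

\begin{proof}
Let $X$ be a well-linked set of size $h+m(h)$ in $G$, and let $G$ be a fundamental graph of $L$. If $G$ has no vertex-minor isomorphic to $H$, then every vertex is $H$-irrelevant. Otherwise, by Theorem~\ref{thm:bouchet}, a copy of $H$ is a fundamental graph of a minor $R$ of $L$. Its vertex set $T$ has $\lambda(T)\leq h$.

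Some $v\in X-T$ has the property that $R$ is a minor of $L/(v,a)$ for all three values $a$. If not, choosing a failing value at each of $m(h)$ vertices of $X-T$ would contradict Theorem~\ref{thm:flexible}. Let $G'$ be locally equivalent to $G$. By Theorem~\ref{thm:bouchet} and \ref{P3}, the graph $G'-v$ is a fundamental graph of one of the systems $L/(v,a)$, and so it has a vertex-minor isomorphic to $H$. The last assertion follows from Theorem~\ref{thm:OS}.
\end{proof}

\section{Finding an irrelevant vertex}\label{sec:algorithm}

The \textit{$T$-folio} of an isotropic system $L$ is the set of its minors on $T$. A vertex $v\notin T$ is \textit{$T$-irrelevant} if all three minors $L/(v,a)$ have the same $T$-folio as $L$.

If $\lambda(T)=j$, then the $T$-folio has at most $\nu(j)=4^{j^2}$ members. Indeed, regard $L_T$ as a subspace of $K^T$. Every minor $R$ on $T$ contains $L_T$, and so is contained in $L_T^\perp$. Thus $R$ corresponds to a $j$-dimensional subspace of the $2j$-dimensional space $L_T^\perp/L_T$.

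Fix $k$, and set
\[
\theta=\max\{k,m(k)\}\qquad\text{and}\qquad\Theta=6\theta+3\,\nu(2\theta)\,m(2\theta).
\]
A \textit{beacon} is a well-linked set of size $\Theta$. Recall that a beacon of a minor of $L$ is also a beacon of $L$. Most of this section is spent on the following theorem.

\begin{restatable}{thm}{findvertex}\label{thm:find}
For fixed $k$, given an isotropic system $L$ and a set $T$ with $\lambda(T)\leq k$ such that $V(L)-T$ contains a beacon, we can find a $T$-irrelevant vertex in polynomial time.
\end{restatable}

The algorithm removes vertices one at a time. At each vertex it also explores the possibility that the removal destroys the minor being sought, in which case the vertex is kept. We arrange that the kept vertices are well-linked, so that by Theorem~\ref{thm:flexible} there are boundedly many of them. This works within one highly connected part of the system. The search supplies explicit assignments for that part, and a second use of Theorem~\ref{thm:flexible} turns these into an irrelevant vertex.

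Suppose that $S$ is a set of bounded size. By computing $\kappa$ for every partition of $S$, we can minimize $\lambda(C)$ subject to any condition on $C\cap S$. In particular, we can list all beacons in polynomial time. The same method tests the properties of beacons and bounded sets defined below.

We first deal with sets which contain no beacon, by the usual dynamic programming.

\begin{lemma}\label{lem:dp}
Suppose that $Z\subseteq V(L)$ contains no beacon and $\lambda(Z)\leq2\theta$. In polynomial time we can list the minors of $L$ on $V(L)-Z$, each with an assignment producing it.
\end{lemma}
\begin{proof}
We may assume that $|Z|\geq2$. Let $G$ be a fundamental graph of $L$. Then $G[Z]$ has no well-linked set of size $\Theta$, so Theorem~\ref{thm:OS} gives a rank-decomposition of $G[Z]$ of width at most $3\Theta+1$. Rooting it, we split $Z$ recursively into two parts, down to single vertices, so that every part $C$ has $\lambda_L(C)\leq3\Theta+1+2\theta$.

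For each part $C$ we store one assignment on $C$ for each minor of $L$ on $V(L)-C$. There are boundedly many such minors. Suppose that $C$ splits into $C_1$ and $C_2$, and that $\sigma_i$ and $\sigma_i'$ are assignments on $C_i$ with $L/\sigma_i=L/\sigma_i'$. Since removals commute,
\[
L/(\sigma_1\cup\sigma_2)=L/(\sigma_1'\cup\sigma_2)=L/(\sigma_1'\cup\sigma_2').
\]
So the list for $C$ is obtained by combining the lists for $C_1$ and $C_2$ and discarding repetitions.
\end{proof}

A beacon $X$ \textit{points to} a set $C$ if $|X\cap C|>\Theta/2$. If $\lambda(C)\leq2\theta$, then well-linkedness gives
\begin{equation}\label{eq:points}
X\text{ points to }C\iff|X\cap C|>\lambda(C)\iff|X-C|\leq\lambda(C),
\end{equation}
and $X$ points to exactly one of $C$ and its complement. A set $C$ \textit{separates} two beacons if $\lambda(C)<\theta$ and exactly one of them points to $C$. A set $Z$ is \textit{coherent} if no two beacons contained in $Z$ are separated by any set.

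The next lemma isolates one highly connected part, in the spirit of the recursion in \cite{GKMarxW}.

\begin{lemma}\label{lem:part}
Under the hypotheses of Theorem~\ref{thm:find}, we can find in polynomial time a coherent set $Z\subseteq V(L)-T$ with $\lambda(Z)\leq2\theta$, and a beacon which points to $Z$.
\end{lemma}
\begin{proof}
The set $Z=V(L)-T$ has all of these properties except possibly coherence. Suppose that $C$ separates two beacons contained in the current set $Z$, and let $\overline C=V(L)-C$. Three applications of submodularity give
\[
\lambda(Z\cap C)+\lambda(Z\cap\overline C)\leq2\lambda(Z)+2\lambda(C)-\lambda(Z\cup C)-\lambda(Z\cup\overline C)\leq\lambda(Z)+2\lambda(C)\leq4\theta.
\]
One of the two beacons points to $Z\cap C$ and the other to $Z\cap\overline C$. So both are proper subsets of $Z$, and one of them has $\lambda\leq2\theta$. Replace $Z$ by that set and repeat.
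\end{proof}

Geelen \cite{Geelen} proved that at least two of the three ways to remove a vertex split no tangle. We need the corresponding statement for beacons.

\begin{lemma}\label{lem:coherent}
If $Z$ is coherent in $L$ and $v\in Z$, then $Z-v$ is coherent in $L/(v,a)$ for at least two values $a\in K^\times$.
\end{lemma}
\begin{proof}
Suppose that $a_1\neq a_2$ and that, for $i=1,2$, a set $C_i$ separates two beacons of $L/(v,a_i)$ contained in $Z-v$. Let $\overline C_i=V(L)-v-C_i$. By Lemma~\ref{lem:twothree} and the symmetry of $\lambda$, both
\[
\lambda_L(C_1\cap C_2)+\lambda_L(\overline C_1\cap\overline C_2)\qquad\text{and}\qquad\lambda_L(C_1\cap\overline C_2)+\lambda_L(\overline C_1\cap C_2)
\]
are at most $2\theta-1$. From each sum choose a set with $\lambda_L<\theta$. The two chosen sets partition one of $C_1,\overline C_1,C_2,\overline C_2$, and by symmetry we may assume that it is $C_1$.

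Let $X$ and $X'$ be the beacons separated by $C_1$, where $X$ points to $C_1$. Both are beacons of $L$. One of the two chosen sets contains more than $\theta$ vertices of $X$, so $X$ points to it by \eqref{eq:points}. The beacon $X'$ points to no subset of $C_1$. This contradicts the coherence of $Z$ in $L$.
\end{proof}

Let $Z$ be a coherent set containing a beacon $X$. A set $D\subseteq Z$ with $|D|\leq\theta$ is \textit{independent} if
\[
\lambda(C)\geq|D\cap C|\quad\text{for every set $C$ to which $X$ does not point.}
\]
Only sets with $\lambda(C)<\theta$ can violate this condition, so it does not depend on the choice of $X\subseteq Z$. Since $X$ cannot point to both a set and its complement, independent sets are well-linked. This notion is independence in the matroid of a tangle, as in \cite{GGRW}.

\begin{lemma}\label{lem:independent}
Let $Z$ be a coherent set containing a beacon, and let $D\subseteq Z$ be independent with $|D|<\theta$. Then $D+v$ is independent for some $v\in Z-D$. For any such $v$ and any $a\in K^\times$, if $Z-v$ is coherent and contains a beacon in $L/(v,a)$, then $D$ is independent in $L/(v,a)$.
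\end{lemma}
\begin{proof}
Fix a beacon $X\subseteq Z$. Call a set $C$ \textit{tight} if $X$ does not point to it and $\lambda(C)=|D\cap C|$. The empty set is tight, and by \eqref{eq:points} every tight set contains fewer than $\theta$ vertices of $X$. If $C_1$ and $C_2$ are tight, then $X$ points to neither $C_1\cap C_2$ nor $C_1\cup C_2$. Submodularity and the independence of $D$ then show that $C_1\cup C_2$ is tight.

So the union of all tight sets is tight, and some $v\in X-D$ lies outside it. If $v\in C$ and $X$ does not point to $C$, then $C$ is not tight, and hence $\lambda(C)\geq|D\cap C|+1$. Thus $D+v$ is independent.

For the second assertion, let $X'\subseteq Z-v$ be a beacon of $L/(v,a)$, and suppose that $X'$ does not point to $C\subseteq V(L)-v$. Then $X'$ is a beacon of $L$ which does not point to $C+v$. By \eqref{eq:monotone} and the independence of $D+v$,
\[
\lambda_{L/(v,a)}(C)\geq\lambda_L(C+v)-1\geq|D\cap C|.\qedhere
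\]
\end{proof}

We now return to the main theorem of this section.

\findvertex*

\begin{proof}
Let $Z$, and a beacon $X$ pointing to $Z$, be given by Lemma~\ref{lem:part}. We build a search tree whose nodes are pairs $(L',D)$. Here $L'$ is obtained from $L$ by a recorded assignment on a subset of $Z$, the set $Z'=Z\cap V(L')$ is coherent in $L'$, and $D\subseteq Z'$. We also require that $D$ is independent in $L'$ whenever $Z'$ contains a beacon of $L'$. The root is $(L,\emptyset)$. A node is processed as follows.
\begin{enumerate}
\item If $Z'$ contains no beacon of $L'$, the node is a \textit{good leaf}. By \eqref{eq:monotone} we have $\lambda_{L'}(Z')\leq2\theta$. Use Lemma~\ref{lem:dp} to list the minors of $L'$ on $V(L)-Z$.
\item If $Z'$ contains a beacon of $L'$ and $|D|=\theta$, the node is a \textit{bad leaf}.
\item Otherwise, choose $v\in Z'-D$ such that $D+v$ is independent, and choose $a$ such that $Z'-v$ is coherent in $L'/(v,a)$. The first child of the node is $(L'/(v,a),D)$, and the second child is $(L',D+v)$.
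\end{enumerate}
By Lemmas~\ref{lem:coherent} and~\ref{lem:independent}, these choices exist and both children satisfy our requirements. Let $n=|V(L)|$. A path from the root passes to a first child at most $n$ times and to a second child at most $\theta$ times. So the tree has at most $(n+\theta+1)^{\theta+1}$ nodes, and it can be built in polynomial time.

Let $\mathcal F$ be the set of all minors listed at good leaves. These are minors of $L$ on $V(L)-Z$, so $|\mathcal F|\leq\nu(2\theta)$. For each of them we know an assignment producing it from $L$.

\begin{claimth}
Every minor $R$ of $L$ on $T$ is a minor of some member of $\mathcal F$.
\end{claimth}
\begin{claimproof}
Walk down from the root. At a node $(L',D)$ with chosen pair $(v,a)$, move to the first child if $R$ is a minor of $L'/(v,a)$. Otherwise move to the second child and set $\varphi_v=a$. At every node $(L',D)$ which we visit, $R$ is a minor of $L'$. Since removals commute, $R$ is not a minor of $L'/(v,\varphi_v)$ for any $v\in D$.

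At a bad leaf, $D$ would be a well-linked set of $L'$ of size $\theta\geq m(k)$, disjoint from $T$. As $\lambda_{L'}(T)\leq k$, this would contradict Theorem~\ref{thm:flexible}. So the walk ends at a good leaf $(L',D)$. If $R=L'/\tau$, then $L'/(\tau|_{Z'})$ belongs to $\mathcal F$ and has $R$ as a minor.
\end{claimproof}

The set $X\cap Z$ is well-linked, and by \eqref{eq:points} it has size at least $\Theta-2\theta>3\,\nu(2\theta)\,m(2\theta)$. Fix $F\in\mathcal F$ and $a\in K^\times$. We apply the algorithm of Theorem~\ref{thm:flexible}, with parameter $2\theta$, to the minor $F$ of $L$ and the constant assignment $a$. From any $m(2\theta)$ vertices of $X\cap Z$, it selects a vertex $v$ such that $F$ is a minor of $L/(v,a)$. Repeating this on the vertices not yet selected, we select all but fewer than $m(2\theta)$ vertices of $X\cap Z$.

There are at most $3\nu(2\theta)$ pairs $(F,a)$, so some vertex $v$ is selected for all of them. Every member of $\mathcal F$ is then a minor of all three systems $L/(v,a)$. By the claim, $v$ is $T$-irrelevant.
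\end{proof}

It remains to deduce the two algorithmic theorems from the introduction.

\rooted*

\begin{proof}
While $V(L)-T$ contains a beacon, use Theorem~\ref{thm:find} to find a $T$-irrelevant vertex $v$, and replace $L$ by $L/(v,a)$ for any $a$, recording the choice. This preserves the $T$-folio and does not increase $\lambda(T)$. When no such beacon remains, apply Lemma~\ref{lem:dp} with $Z=V(L)-T$.
\end{proof}

\mainthm*

\begin{proof}
Let $G$ be a fundamental graph of $L$. For the second problem, use Theorem~\ref{thm:rooted} to list the minors of $L$ on $V(H)$, and compute a fundamental graph of each. By Theorem~\ref{thm:bouchet}, the graph $H$ is a vertex-minor of $G$ if and only if it is locally equivalent to one of these graphs. Local equivalence of two graphs on the same vertex set can be decided in polynomial time \cite{Bouchet91}.

For the first problem, try every injection of $V(H)$ into $V(G)$. Its image has cut-rank at most $|V(H)|$, so each case is an instance of the second problem with $k=|V(H)|$.
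\end{proof}

\end{document}
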